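# The MinA scalar compactness conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov and Sormani conjectured that closed three-manifolds with nonnegative scalar curvature, bounded volume and diameter, and a lower bound on the area of closed minimal surfaces are precompact under volume preserving intrinsic flat convergence, with limits having Euclidean tangent cones almost everywhere. We disprove both assertions. In fact, the distance function of any closed Riemannian three-manifold can be shrunk to approximate any smaller intrinsic pseudometric, with arbitrarily small loss in scalar curvature, volume, and the least area of a stationary integral varifold. The method also disproves the Marques–Neves sphere stability conjecture and a noncollapsing conjecture of Sormani and Wenger. In the positive direction, we prove that scalar curvature lower bounds pass to the smooth part of every volume preserving intrinsic flat limit of closed three-manifolds.

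## 1. Introduction

Three-manifolds are connected and oriented. We write $R$ for scalar curvature and $\operatorname{MinA}$ for the infimum of the areas of closed minimal surfaces. A sequence converges in the *volume preserving intrinsic flat* ($\mathcal{VF}$) sense if it converges in the intrinsic flat sense [SW] and the volumes converge to the mass [AK] of the limit.

**Conjecture 1** (Gromov–Sormani; [So, Conjecture 4.1], [TW, Conjecture 1.1]). *Let $M_j$ be closed Riemannian three-manifolds with*
$$R\ge0,\qquad \operatorname{Vol}\le V_0,\qquad \operatorname{Diam}\le D_0,\qquad \operatorname{MinA}\ge A_0>0. \tag{H}$$
*Then a subsequence $\mathcal{VF}$-converges to a three-dimensional rectifiable space. The limit is a connected geodesic space with Euclidean tangent cones almost everywhere and nonnegative generalized scalar curvature.*

We also consider two related conjectures.

**Conjecture 2** (Marques–Neves; [So, Conjecture 9.1]). *Three-spheres with bounded volume and diameter, $R\ge 6-1/j$ and $\operatorname{MinA}\ge4\pi-1/j$ $\mathcal{VF}$-converge to the unit sphere.*

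**Conjecture 3** (Sormani–Wenger; [SW, Conjecture 4.18]). *An intrinsic flat convergent sequence of three-manifolds with positive scalar curvature, a uniform lower volume bound and no interior minimal surfaces converges without cancellation to a nonzero space.*

### Previous results

Park, Tian and Wang [PTW] treated Conjecture 1 for rotationally symmetric metrics. Tian and Wang [TW] proved that warped products $g_{S^2}+f_j^2d\varphi^2$ satisfying (H) subconverge in every $L^q$, $q<\infty$, to a metric with nonnegative distributional scalar curvature. They also bounded the lengths of closed geodesics from below. For other special classes see [ATW], [STY] and the references in [WW]. Stufflebeam and Sweeney [SS] treated Conjecture 2 under rotational symmetry.

Tunnel constructions give wild limits [BDS], but have $\operatorname{MinA}\to0$. Kazaras and Xu [KX1, KX2], following higher-dimensional examples of Lee, Naber and Neumayer [LNN], introduced *drawstrings*, which shorten a curve at almost no cost in scalar curvature. For a fixed curve they obtain a MinA bound that depends on the curve. This disproves the MinA stability conjecture for tori and gives $\mathcal{VF}$ limits with one non-Euclidean point, which is compatible with Conjecture 1 as stated. They also realize conformally smaller metrics as limits of distance functions, extending Lee and Topping [LT], but without a MinA bound. Conjecture 1 is recorded as open in November 2026 in [Ru].

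Mazurowski and Yao [MY1] proved that $R\ge\kappa$ passes to a smooth closed three-manifold $M$ if the volumes converge and there are smooth surjections $M_j\to M$ with Lipschitz constants tending to $1$. In [MY2] they proved the corresponding result for $R\ge 0$ under uniformly bi-Lipschitz convergence in measure.

### New results

For a closed three-manifold $(M,g)$, let $\mathcal A(g)$ be the infimum of the masses of nonzero stationary integral $2$-varifolds. By the monotonicity formula,
$$\operatorname{MinA}(g)\ge\mathcal A(g)>0 .$$
This holds whether MinA is defined using embedded or immersed surfaces. On the unit sphere $\mathcal A=4\pi$. Indeed, the cone over a stationary integral varifold of mass $A$ is stationary in $\mathbb R^4$, and its vertex density $A/4\pi$ is at least $1$.

Call a pseudometric $d$ on $M$ *intrinsic* if, for all $x,y\in M$ and $\eta>0$, there is a continuous path $c:[0,\ell]\to M$ from $x$ to $y$ with
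$$\big|\,d(c(t),c(t'))-|t-t'|\,\big|\le\eta\qquad\text{for all }t,t'. \tag{1.1}$$
For example, the length pseudometric $d_F$ of a continuous field of seminorms $F$ is intrinsic. To see this, parametrize an almost minimizing path by $F$-length plus a small multiple of its original parameter.

If $d\le d_g$, the map $\Phi_d:M\to C(M)$, $x\mapsto d(x,\cdot)$, is $1$-Lipschitz, and its image is the metric quotient $M/d$. Let $M_d$ be the integral current space defined by $(\Phi_d)_\#[\![M]\!]$.

**Theorem A.** *Let $(M,g)$ be a closed Riemannian three-manifold and $d$ a pseudometric on $M$. The following are equivalent.*

1. *$d$ is intrinsic and $d\le d_g$.*
2. *There are smooth metrics $g_j$ on $M$ with*
$$R_{g_j}\ge R_g-\tfrac1j,\qquad \mathcal A(g_j)\ge\mathcal A(g)-\tfrac1j,\qquad g_j\to g\ \text{ in }W^{1,2},\qquad d_{g_j}\to d\ \text{ uniformly}.$$

*For any such sequence, $\operatorname{Vol}(g_j)\to\operatorname{Vol}(g)$. Moreover $(M,g_j)$ converges to $M/d$ in the Gromov–Hausdorff sense and to $M_d$ in the intrinsic flat sense.*

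**Corollary B.** *Conjectures 1 and 2 are false. More precisely, let $M$ be a closed three-manifold admitting positive scalar curvature. Each of the following occurs for some sequence of metrics on $M$ satisfying (H).*

* *(a) The diameters tend to zero, the volumes have a positive limit, and no subsequence $\mathcal{VF}$-converges.*
* *(b) The sequence $\mathcal{VF}$-converges, and every tangent cone at every point of the limit is $(\mathbb R^3,\|\cdot\|_\infty)$.*
* *(c) The intrinsic flat limit is any prescribed Riemannian metric on $M$.*
* *(d) For $M=S^3$, the intrinsic flat limit is a disjoint union of two round spheres.*

*On $S^3$, cases (a), (b) and (d) occur with $R\ge6-1/j$, $\operatorname{MinA}\ge4\pi-1/j$ and $\operatorname{Vol}\to2\pi^2$.*

Several natural additional hypotheses do not restore compactness.

**Theorem C.**

* *(a) Let $g=g_{S^2}+d\varphi^2$ on $S^2\times S^1$. There are warped products $g_j=e^{2\phi_j}g_{S^2}+f_j^2d\varphi^2$ satisfying (H), with $\frac19g\le g_j\le10g$ and no closed geodesic of length less than $2$, such that no subsequence $\mathcal{VF}$-converges.*
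* *(b) There are metrics on the closed three-ball with $R\ge5$, a fixed round convex boundary, volumes tending to a positive limit, and no closed minimal surfaces, whose intrinsic flat limit is zero. Thus Conjecture 3 is false.*

The curvature assertion of Conjecture 1, on the other hand, holds wherever it has a classical meaning. This needs no MinA bound. Call a point of an integral current space *smooth* if it has a neighbourhood isometric to an open subset of a smooth Riemannian manifold, on which the current is integration with multiplicity one.

**Theorem D.** *Suppose closed Riemannian three-manifolds $M_j$ with $R\ge\kappa$ $\mathcal{VF}$-converge to an integral current space $X$. Then $R\ge\kappa$ at every smooth point of $X$.*

No maps $M_j\to X$ are assumed, and $X$ may be singular elsewhere. In particular, Theorem D proves Gromov's $(\alpha,\beta)$-cobordism conjecture in dimension three, under the volume convergence hypothesis he suggested ([Gr, §6.8], [MY1, Conjecture 4]). Indeed, such a cobordism bounds the intrinsic flat distance by $\beta$. By Corollary B(c), volume preservation cannot be omitted from Theorem D, even under (H).

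We make no claim about curvature at singular points, or about whether a $\mathcal{VF}$ limit under (H) must be geodesic.

The main new ingredient is Proposition 3.1. It says that every minimal surface of a thin drawstring metric is almost stationary for the original metric, *including across the string*. This yields an area bound independent of the string, so drawstrings can be iterated freely.

## 2. Drawstrings

We use the ansatz of Kazaras and Xu, with an explicit profile suited to Section 3.

Fix a closed three-manifold $(M,g)$, a finite disjoint union $\Gamma$ of smooth embedded circles, and $a>0$. In Sections 2 and 3, constants $C$ depend only on these data. The symbol $o(1)$ refers to uniform convergence as a parameter $k\to\infty$.

Let $r=d_g(\cdot,\Gamma)$, and fix $r_0<1/10$ smaller than the normal injectivity radius of $\Gamma$. On $\{r\le r_0\}$, let $t$ be the arclength parameter of the nearest point of $\Gamma$. Its level sets are the normal discs. Put $N=|dt|^{-1}$ and $\nu=N\nabla t$, and write
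$$g=\gamma+N^2dt^2 .$$
Here $\gamma$, $N$ and $\nu$ are smooth across $\Gamma$. Off $\Gamma$, take an orthonormal frame $e_1=\nabla r$, $e_2$, $e_3=\nu$. Note that $\nu$ annihilates functions of $r$. The smooth function $r^2/2$ has Hessian $\gamma$ along $\Gamma$, so
$$\nabla^2r=r^{-1}e_2\otimes e_2+O(1),\qquad \Delta_\gamma r=r^{-1}+O(1),\qquad [e_1,\nu]=O(1), \tag{2.1}$$
where $\Delta_\gamma$ is the Laplacian of the discs.

For large $k$, define
$$\sigma=\exp(-e^{3k}),\quad \varrho=\sqrt{r^2+\sigma^2},\quad s=\log(1/\varrho),\quad L=\log s,\quad m=\frac1{\varrho s}=\frac{e^s}{s}.$$
On $[0,r_0]$ we have $s\ge2$, $0<L\le L(0)=3k$ and $m\ge s$. Also $m$ decreases in $r$. With primes denoting $r$-derivatives,
$$L'=-\frac r{\varrho^2s},\qquad L''+\frac{L'}r=-\frac{2\sigma^2}{\varrho^4s}-\frac{r^2}{\varrho^4s^2}.$$
Consequently
$$|L'|\le m\le\frac1r,\qquad L''+\frac{L'}r\le-m^2,\qquad\int_0^{r_0}m\,dr\le6k,\qquad\int_0^{r_0}m^2r\,dr\le1. \tag{2.2}$$
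For the third estimate, use $m\le1/\sigma$ when $r\le\sigma$ and $m\le\sqrt2|L'|$ when $r\ge\sigma$. For the fourth, use $m^2r=|s'|/s^2$.

Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\delta=k^{-1/2}$ and
$$u=-a\,\beta(L/k),\qquad w=k^{-3/2}\big(1-\beta(r/\delta)\big)L,$$
$$g_k=e^{2(w-u)}\gamma+e^{2u}N^2dt^2 .$$
Both $u$ and $w$ are smooth functions of $r^2$. We have $u=-a$ on $\Gamma$ and $\operatorname{spt}u\subset\{s\ge e^k\}\subset\{r<\delta\}$. Thus $g_k$ extends to a smooth metric on $M$, equal to $g$ on $\{r\ge2\delta\}$.

On $\{\delta\le r\le2\delta\}$ we have $L\le\log k$ and $r|L'|+r^2|L''|\le C$. Hence $|w'|/r+|w''|\le Ck^{-1/2}\log k$ there. On $\{r\le\delta\}$, $m\to\infty$ uniformly. Together with (2.1) and (2.2), these facts give
$$-a\le u\le0\le w\le3k^{-1/2},\qquad |u'|\le Cm/k,\qquad |w'|\le k^{-3/2}m+o(1), \tag{2.3}$$
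$$-\Delta_\gamma w\ge\tfrac12k^{-3/2}m^2\ \text{ on }\{r\le\delta\},\qquad \Delta_\gamma w=o(1)\ \text{ on }\{r\ge\delta\}. \tag{2.4}$$

For a pseudometric $D$ and a set $I$, the pseudometric obtained by collapsing $I$ is
$$(D/I)(x,y)=\min\{D(x,y),\,D(x,I)+D(y,I)\}.$$

**Lemma 2.1.**

1. *$e^{-2a}g\le g_k\le e^{2a+o(1)}g$, and $g_k\to g$ in $W^{1,2}$.*
2. *$R_{g_k}\ge R_g-o(1)$.*
3. *$d_{g_k}\le d_g+o(1)$. If $\Gamma$ is connected, then $|d_{g_k}-d_g/\Gamma|\le e^{-a}\operatorname{length}_g(\Gamma)+o(1)$.*

*Proof.* (1) The bounds follow from (2.3). The tensor $g_k-g$ is bounded and supported in $\{r\le2\delta\}$, where $|\nabla(g_k-g)|\le C(1+m/k)$. Now use the last estimate in (2.2).

(2) Let $K$, $A$, $H$ be the Gauss curvature, shape operator and mean curvature of the discs. The Gauss equation and the variation formula for $H$ give $R_g=P-Q$, where
$$P=2K-2\Delta_\gamma N/N,\qquad Q=|A|^2+H^2+2\nu(H)$$
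are bounded. For $g_k$, the discs have metric $e^{2(w-u)}\gamma$, lapse $e^uN$ and unit normal $e^{-u}\nu$. Since $\nu(u)=\nu(w)=0$, their shape operator is $e^{-u}A$. In the same formula for $g_k$, the terms $\Delta_\gamma u$ cancel, leaving
$$R_{g_k}=e^{2(u-w)}\Big(P-2\Delta_\gamma w-2u'^2-4u'e_1(\log N)\Big)-e^{-2u}Q .$$
Off $\operatorname{spt}u$, this is at least $R_g-o(1)$ by (2.3) and (2.4). On $\operatorname{spt}u$ we have $m\ge e^k$, and the parenthesis is at least $(k^{-3/2}-Ck^{-2})m^2-C$. So $R_{g_k}\to+\infty$ uniformly there.

(3) Any two points off $\Gamma$ are joined by almost $g$-minimizing paths that avoid $\Gamma$. Hence $\limsup d_{g_k}\le d_g$ on a dense set of pairs. By (1) the functions $d_{g_k}$ are equi-Lipschitz, so this holds uniformly.

The $g_k$-length of $\Gamma$ is $e^{-a}\operatorname{length}_g(\Gamma)$, which gives the upper bound in the second assertion. For the lower bound, a path from $x$ to $y$ that avoids $\{r\le2\delta\}$ has unchanged length. Any other path has $g_k$-length at least $r(x)+r(y)-4\delta$. ∎

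## 3. Minimal surfaces in a drawstring metric

An integral $2$-varifold is given by a rectifiable set $S$ and an integer multiplicity $\theta$. Write $\mu=\theta\,\mathcal H^2_g|_S$ for its area measure in the *original* metric. All norms and derivatives in this section refer to $g$.

**Proposition 3.1.** *There are $\varepsilon_k\to0$ such that, for large $k$, every $g_k$-stationary integral $2$-varifold satisfies*
$$\mu(\{r\le\tau\})\le C\tau\,\mu(M)\qquad\text{for all }\tau>0, \tag{3.1}$$
$$\Big|\int\operatorname{div}_SY\,d\mu\Big|\le\varepsilon_k\|Y\|_{C^1}\,\mu(M)\qquad\text{for all smooth vector fields }Y\text{ on }M. \tag{3.2}$$

*Proof.* **Step 1: the first variation.** Let $n$ be a $g$-unit normal to $S$, and let $n_i=\langle n,e_i\rangle$. These components are defined almost everywhere in the tube, since $\mu(\Gamma)=0$.

Passing from $g$ to $g_k$ multiplies the area of planes containing $\nu$ by $e^w$. It multiplies the area of $\nu^\perp$ by $e^{2w-2u}$. The $g_k$-area measure is therefore $e^wG\,\mu$, where
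$$G=\sqrt{1+qn_3^2},\qquad q=e^{2w-4u}-1 .$$
By (2.2) and (2.3),
$$0\le q\le C,\qquad \operatorname{spt}q\subset\{r\le2\delta\},\qquad r|q'|+r|w'|=o(1). \tag{3.3}$$

Regard $n$ as a covector and put $B=g^{-1}+q\,\nu\otimes\nu$, so that $G^2=B(n,n)$. The image of the varifold under an orientation preserving diffeomorphism $\Psi$ has $g_k$-area
$$\int(e^w\circ\Psi)\,\det D\Psi\,\sqrt{(\Psi^*B)(n,n)}\,d\mu .$$
Differentiating along the flow of a vector field $X$ gives
$$0=\int\Big(G\operatorname{div}(e^wX)+\frac{e^w}{2G}(\mathcal L_XB)(n,n)\Big)d\mu,$$
where
$$(\mathcal L_XB)(n,n)=-2\langle\nabla_nX,n\rangle+X(q)n_3^2+2qn_3\langle[X,\nu],n\rangle .$$
Take $X=e^{-w}Y$ and use $\nu(w)=0$. We obtain
$$\int G^{-1}\big(\operatorname{div}_SY+\mathcal R(Y)\big)\,d\mu=0, \tag{3.4}$$
with
$$\mathcal R(Y)=w'n_1\langle Y,n\rangle+\tfrac12q'n_3^2\langle Y,e_1\rangle+qn_3^2\operatorname{div}Y+qn_3\langle[Y,\nu],n\rangle .$$
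The difficult term is the one containing $q'$, because $\int|q'|\,dr$ does not tend to zero. We will control it through its factor $n_3^2$.

**Step 2: an area and tilt estimate.** We test with a radial field, as in Allard's study of varifolds near a boundary [Al2]. For $\tau>0$ let
$$b=\frac r{\sqrt{r^2+\tau^2}},\qquad \zeta=1-\beta(2r/r_0),\qquad Y=\zeta b\,e_1 .$$
This field is smooth because $re_1=\nabla(r^2/2)$. We have $0\le b\le1$, $b'\ge0$ and $1-n_2^2=n_1^2+n_3^2$. So (2.1) gives, with $C$ independent of $\tau$,
$$\operatorname{div}_SY\ge\zeta b'(1-n_1^2)+\frac{\zeta b}r(n_1^2+n_3^2)-C,\qquad \operatorname{div}Y\ge-C,\qquad |[Y,\nu]|\le C .$$
By (3.3), for large $k$,
$$\mathcal R(Y)\ge\zeta b\big(w'n_1^2+\tfrac12q'n_3^2\big)-C\ge-\frac{\zeta b}{2r}(n_1^2+n_3^2)-C .$$
Since $1\le G\le C$, equation (3.4) yields
$$\int_{\{r\le r_0/2\}}\Big(b'(1-n_1^2)+\frac b{2r}(n_1^2+n_3^2)\Big)d\mu\le C\mu(M).$$
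On $\{r\le\tau\}$, both $b'$ and $b/(2r)$ are at least $1/(3\tau)$. This proves (3.1) for $\tau\le r_0/2$, and (3.1) is trivial for larger $\tau$. Letting $\tau\to0$ instead gives
$$\int_{\{r\le r_0/2\}}\frac{n_3^2}r\,d\mu\le C\mu(M). \tag{3.5}$$

**Step 3: the error terms.** By (3.3) and (3.5),
$$\int|q'|n_3^2\,d\mu=o(1)\mu(M).$$
By (3.1) and (3.3), $\int q\,d\mu\le C\delta\mu(M)$. Since $m$ is decreasing, (3.1), the layer cake formula and (2.2) give
$$\int_{\{r\le r_0\}}m\,d\mu\le C\mu(M)\int_0^{r_0}m\,dr\le Ck\,\mu(M).$$
Thus $\int|w'|\,d\mu=o(1)\mu(M)$ by (2.3).

For an arbitrary field $Y$, these three bounds show that $\int|\mathcal R(Y)|\,d\mu\le o(1)\|Y\|_{C^1}\mu(M)$. Finally $0\le1-G^{-1}\le q$, so (3.4) implies (3.2). ∎

The constants above depend on $\Gamma$ and $a$, but the following conclusion does not.

**Corollary 3.2.** $\liminf_{k\to\infty}\mathcal A(g_k)\ge\mathcal A(g)$.

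*Proof.* Suppose that, along a subsequence, $V_k$ are nonzero $g_k$-stationary integral varifolds of $g_k$-mass at most $A_1$. Their $g$-area measures satisfy $\mu_k(M)\le A_1$, since $e^wG\ge1$.

Fix $\tau$ with $C\tau<1$ in (3.1). Then $\operatorname{spt}\mu_k$ contains a point with $r>\tau$. Since $V_k$ is $g$-stationary on $\{r>2\delta\}$, the monotonicity formula bounds $\mu_k(M)$ below by a positive constant independent of $k$.

A subsequence therefore converges, as varifolds in $(M,g)$, to a nonzero varifold $V$ of mass at most $A_1$. By (3.2), $V$ is stationary on all of $M$. By Allard's compactness theorem [Al1], it is integral on $M\setminus\Gamma$. By (3.1), it has no mass on $\Gamma$. So $V$ is a nonzero stationary integral varifold, and $\mathcal A(g)\le A_1$. ∎

## 4. Proof of Theorem A

The first lemma proves $(2)\Rightarrow(1)$ and the convergence assertions.

**Lemma 4.1.** *Suppose $g_j\to g$ in $W^{1,2}$ and $d_{g_j}\to d$ uniformly. Then $d$ is intrinsic, $d\le d_g$, and $\operatorname{Vol}(g_j)\to\operatorname{Vol}(g)$. The Gromov–Hausdorff limit is $M/d$ and the intrinsic flat limit is $M_d$.*

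*Proof.* For large $j$, minimizing $g_j$-geodesics satisfy (1.1). Gromov–Hausdorff convergence is immediate from uniform convergence.

By Sobolev embedding, $g_j\to g$ in $L^6$. Hence the volumes converge and $\operatorname{Vol}(g+g_j)$ is bounded. The largest eigenvalue $\lambda_j$ of $g_j$ relative to $g$ tends to $1$ in $L^6$. Since $|\nabla d_{g_j}(x,\cdot)|_g^2\le\lambda_j$, the continuous function $d(x,\cdot)$ has weak gradient of norm at most $1$. Thus $d\le d_g$.

Choose $\epsilon_j\to0$ with $\epsilon_j>\sup|d_{g_j}-d|$. Define $H_j:[0,\epsilon_j]\times M\to C(M)$ by
$$H_j(t,x)=(1-t/\epsilon_j)\,\Phi_d(x)+(t/\epsilon_j)\,d_{g_j}(x,\cdot).$$
This map is $\sqrt2$-Lipschitz for the metric $dt^2+g+g_j$. At $t=\epsilon_j$ it embeds $(M,d_{g_j})$ isometrically. The pushforward of the cylinder is thus a filling between the currents of $(M,g_j)$ and $M_d$. Its mass is at most $4\epsilon_j\operatorname{Vol}(g+g_j)$, which tends to zero. ∎

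Let $\mathcal D$ be the set of pseudometrics for which Theorem A(2) holds. It contains $d_g$ and is closed under uniform limits. By Lemma 4.1, all its members are at most $d_g$.

**Lemma 4.2.** *If $D\in\mathcal D$ and $I$ is the image of a continuous path, then $D/I\in\mathcal D$.*

*Proof.* Take a metric $g'$ far along a sequence realizing $D$. Choose a smooth embedded circle $\Gamma$ that is Hausdorff close to $I$ with respect to $g'$. Such a circle is obtained by traversing the path forwards and backwards, smoothing, and perturbing. Then $d_{g'}/\Gamma$ is uniformly close to $D/I$.

Apply Section 2 to $(M,g')$ and $\Gamma$, choosing first $a$ and then $k$ large. Lemma 2.1 and Corollary 3.2 make all the additional errors as small as we wish. Here we use that $g$ and $g'$ define equivalent $W^{1,2}$ norms. ∎

Next we shorten one distance to its target value without making any other distance too short.

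**Lemma 4.3.** *Let $d\le d_g$ be intrinsic, let $\eta>0$, and let $D\in\mathcal D$ satisfy $D\ge d-\eta$. For any $x,y\in M$ there is $D'\in\mathcal D$ with*
$$d-6\eta\le D'\le D,\qquad D'(x,y)\le d(x,y)+2\eta .$$

*Proof.* Take a path $c$ as in (1.1). Choose $0=t_0<\dots<t_n=\ell$ so that each $I_i=c([t_{i-1},t_i])$ has $d_g$-diameter at most $\eta$. Put $z_i=c(t_i)$.

Set $D_0=D$. Inductively, call $i$ *active* if $D_{i-1}(x,I_i)\ge t_i$. Put $D_i=D_{i-1}/I_i$ if $i$ is active, and $D_i=D_{i-1}$ otherwise. By Lemma 4.2, $D'=D_n$ belongs to $\mathcal D$.

We claim that $D_i(x,z_i)\le t_i+\eta$. If $i$ is not active, this follows from the diameter bound on $I_i$. If $i$ is active, then $D_i(x,z_i)\le D_{i-1}(x,z_{i-1})$, and the claim follows by induction. In particular,
$$D'(x,y)\le\ell+\eta\le d(x,y)+2\eta .$$

For every active $l$ and every point $z$,
$$D_l(x,z)\ge\min\{D_{l-1}(x,z),t_l\}.$$
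Since the $t_l$ increase, it follows that $t_i\le D'(x,z_i)\le t_i+\eta$ for every active $i$. Hence, for active $i$ and $l$,
$$D'(z_i,z_l)\ge|t_i-t_l|-\eta\ge d(z_i,z_l)-2\eta .$$

Now $D'(p,p')$ is the infimum of the costs of chains from $p$ to $p'$, where moves within an active $I_i$ are free and other moves cost their $D$-distance. A chain with no free move costs at least $d(p,p')-\eta$. If the first free move is in $I_i$ and the last is in $I_l$, the cost is at least
$$D(p,I_i)+D'(z_i,z_l)+D(I_l,p')\ge d(p,z_i)+d(z_i,z_l)+d(z_l,p')-6\eta .$$
This is at least $d(p,p')-6\eta$. ∎

*Proof of $(1)\Rightarrow(2)$.* Fix $\epsilon>0$ and a finite $\epsilon$-net of $(M,g)$, with $J$ pairs of points. Starting from $D=d_g$ and $\eta=6^{-J}\epsilon$, apply Lemma 4.3 to each pair in turn, multiplying $\eta$ by $6$ after each step.

The resulting $D\in\mathcal D$ satisfies $D\ge d-\epsilon$ everywhere and $D\le d+2\epsilon$ on the net. Since both $D$ and $d$ are at most $d_g$, we get $|D-d|\le6\epsilon$ everywhere. As $\mathcal D$ is closed, $d\in\mathcal D$. ∎

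## 5. The counterexamples

*Proof of Corollary B.* Fix $g$ with $R_g>0$. Every sequence given by Theorem A satisfies (H) for large $j$, with $A_0=\mathcal A(g)/2$. If $g$ is the unit round metric, the sequence also satisfies the last assertion of the corollary. It remains to choose $d$.

(a) Take $d=0$. The intrinsic flat limit is the zero space, while the volumes tend to $\operatorname{Vol}(g)>0$.

(b) Closed oriented three-manifolds are parallelizable. Choose a global $g$-orthonormal coframe $\theta^1,\theta^2,\theta^3$, put $F(v)=\max_i|\theta^i(v)|\le|v|_g$, and take $d=d_F$. This metric is bi-Lipschitz to $d_g$. Let $T$ be the current of $M_d$. Since $d\le d_g$, we have $\|T\|\le\operatorname{vol}_g$.

Given $p$, choose coordinates with $dx^i=\theta^i$ at $p$. For any $\epsilon>0$, they are $(1+\epsilon)$-bi-Lipschitz from a small $d$-ball about $p$ into $(\mathbb R^3,\|\cdot\|_\infty)$. This identifies the tangent cones.

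Each $x^i$ extends from this ball to a $(1+\epsilon)$-Lipschitz function on $(M,d)$. For Borel sets $E$ in a sufficiently small ball about $p$, the definition of mass then gives
$$\|T\|(E)\ge(1+\epsilon)^{-3}\Big|\int_Edx^1\wedge dx^2\wedge dx^3\Big|\ge(1+\epsilon)^{-4}\operatorname{vol}_g(E).$$
Hence $\|T\|=\operatorname{vol}_g$. So the limit is all of $(M,d)$, and the convergence is volume preserving.

(c) Given a metric $\bar g$, multiply $g$ by a constant so that $g\ge\bar g$. Take $d=d_{\bar g}$.

(d) Write the round metric as $d\rho^2+\sin^2\!\rho\,g_{S^2}$. Let $f=\frac13\sin3\rho$ on $[0,\frac\pi3]\cup[\frac{2\pi}3,\pi]$, and $f=0$ in between. Then $0\le f\le\sin\rho$. Take $d=d_F$ with $F^2=d\rho^2+f^2g_{S^2}$. The quotient consists of two round spheres of radius $1/3$ joined by a segment. The segment carries no three-dimensional mass, so $M_d$ consists of the two spheres. ∎

*Proof of Theorem C(a).* Use Section 2 with $a=\log3$ and $\Gamma=P_j\times S^1$, where $P_j$ is a finite $1/j$-net of $S^2$. Then
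$$g_k=e^{2\phi}g_{S^2}+e^{2u}d\varphi^2,\qquad \phi=w-u\ge0 .$$
The $j$-th metric $g_j$ is obtained by taking $k$ sufficiently large in terms of $j$. Lemma 2.1 and Corollary 3.2 give (H), the bi-Lipschitz bounds, and $g_j\to g$ in $W^{1,2}$.

By Arzelà–Ascoli, every subsequence has a further subsequence along which $d_{g_j}$ converges uniformly to some $d$. Performing all vertical motion along $\Gamma$ shows that
$$d\le d_{S^2}+\tfrac13d_{S^1}\le\sqrt2\,d_{\bar g},\qquad \bar g=g_{S^2}+\tfrac19d\varphi^2 .$$
By Lemma 4.1, the intrinsic flat limit has mass at most $2^{3/2}\operatorname{Vol}(\bar g)=\frac{2\sqrt2}3\operatorname{Vol}(g)$. This is less than the limit of the volumes.

It remains to bound the lengths of closed geodesics. For fixed $j$, we claim that $\int_{S^2}|\Delta\phi|\to0$ as $k\to\infty$. By (2.4), $\int|\Delta w|=2\int(\Delta w)_+=o(1)$. On $\{r\le\delta\}$, the function $L$ is superharmonic with bounded boundary flux. So by (2.2),
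$$\int|\Delta u|\le\frac Ck\int_{\{r\le\delta\}}(|\Delta L|+m^2)\le\frac Ck .$$
This proves the claim.

Along a geodesic, $e^{2u}\dot\varphi$ is constant. Hence, as in [TW], a closed geodesic either winds around $S^1$ or lies in the base. In the first case its length is at least $2\pi/3>2$.

In the second case, suppose its length is less than $2$. It contains a simple geodesic loop, which bounds a disc $\Omega$ inside a round ball of radius $1$. Gauss–Bonnet gives
$$\pi\le\int_\Omega(1-\Delta\phi)\,dA_{S^2}\le2\pi(1-\cos1)+o(1).$$
This is impossible for large $k$, since $\cos1>1/2$. ∎

*Proof of Theorem C(b).* Let $W=\{\rho\le\pi/4\}$ be a geodesic ball in the unit sphere. The field $Y=-\nabla\cos\rho$ has divergence $2\cos\rho>1$ on every $2$-plane in $W$.

Take an $\epsilon$-dense embedded circle $\Gamma$ in the interior of $W$, and choose $a$ with $e^{-a}\operatorname{length}(\Gamma)<\epsilon$. For large $k$, estimate (3.2) shows that $(W,g_k)$ contains no closed minimal surface. Moreover $R_{g_k}\ge5$, the metric is unchanged near $\partial W$, and the volume changes by less than $\epsilon$.

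Joining points to $\Gamma$ by shortest $g$-segments shows that the diameter of $(W,g_k)$ is at most $4\epsilon$. Coning off an isometric copy in $C(W)$ bounds its intrinsic flat distance to zero by a universal constant times $\epsilon(\operatorname{Vol}W+\operatorname{Area}\partial W)$. Let $\epsilon\to0$. ∎

## 6. Proof of Theorem D

We follow the idea of Mazurowski and Yao [MY1] of comparing $\mu$-bubbles with a small geodesic sphere. Since no almost $1$-Lipschitz maps are available, we make the comparison using metric currents in a common ambient space. Perimeters under $\mathcal{VF}$ convergence were previously studied by Jauregui and Lee [JL].

We use the following published facts. *Narrow* convergence of measures means convergence against bounded continuous functions.

* **(F1)** [SW, Theorem 4.2] An intrinsic flat convergent sequence and its limit embed isometrically in a complete separable metric space $Z$, in which the currents converge weakly.
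* **(F2)** [AK, Theorems 5.2 and 8.5] Let $S_j$ be integral currents in $Z$ such that the measures $\|S_j\|+\|\partial S_j\|$ are uniformly bounded and uniformly tight. Then a subsequence converges weakly to an integral current.
* **(F3)** [AK, §3] Mass is weakly lower semicontinuous on open sets. Consequently, if $S_j\to S$ weakly and $\mathbf M(S_j)\to\mathbf M(S)$, then $\|S_j\|\to\|S\|$ narrowly.
* **(F4)** [DGP] Put $\operatorname{lip}h(z)=\lim_{t\to0}\operatorname{Lip}(h|_{B(z,t)})$. A bounded Lipschitz function on a subset of $Z$ has a bounded Lipschitz extension to $Z$ with the same value of $\operatorname{lip}$ at each point of that subset.

On a Riemannian manifold, metric integral currents and their masses agree with the classical ones [AK, §§9, 11].

Embed the $M_j$ and $X$ in $Z$ by (F1). Let $T$ be the limit current, $\mu=\|T\|$, and $\mu_j=\operatorname{vol}_{M_j}$. By (F3), $\mu_j\to\mu$ narrowly. In particular, the $\mu_j$ are uniformly tight. Suppose that $R(p)<\kappa$ at a smooth point $p$, and let $\rho=d_Z(p,\cdot)$. In this section, constants $C$ are independent of $j$.

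**Step 1: the prescribed mean curvature.** For small $r>0$, let $\Omega=X\cap\{\rho<r\}$ and $\Sigma=X\cap\{\rho=r\}$. Put $H=\Delta\rho$ near $\Sigma$ in $X$. On $\Sigma$, normal coordinates give
$$\partial_\rho H=-2r^{-2}+O(1),\qquad |\nabla^\Sigma H|=O(1),\qquad |\mathring A|=O(r).$$
Thus $|\nabla H|=-\partial_\rho H+O(r^2)$. The Riccati and Gauss equations give
$$-2\partial_\rho H=R-2K_\Sigma+\tfrac32H^2+|\mathring A|^2 .$$
By Gauss–Bonnet, we can fix $r$ so small that
$$\int_\Sigma\big(\kappa+\tfrac32H^2-2|\nabla H|\big)=8\pi+\int_\Sigma\big(\kappa-R+O(r^2)\big)>8\pi, \tag{6.1}$$
and so that $X\cap\{\rho\le3r\}$ is a compact smooth normal ball.

Let $Y=\chi(\rho)\nabla\rho$, where $\chi$ is a smooth function with values in $[0,1]$, supported in $(r/2,2r)$ and equal to $1$ near $r$. On $\operatorname{spt}T$ define the bounded Lipschitz functions
$$\omega=\min(\rho-r,r),\qquad h=\operatorname{div}Y-\epsilon\omega ,$$
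with $\operatorname{div}Y$ extended by zero. Fix $\epsilon>0$ so small that the integral in (6.1) still exceeds $8\pi$ with $h$ in place of $H$.

Extend $h$ to $Z$ by (F4). The function $\operatorname{lip}h$ is bounded and upper semicontinuous, so it is a decreasing limit of bounded continuous functions. It equals $|\nabla h|$ on $\Sigma$. Hence there is a bounded continuous $\Lambda\ge\operatorname{lip}h$ on $Z$ with
$$\int_\Sigma\big(\kappa+\tfrac32h^2-2\Lambda\big)>8\pi. \tag{6.2}$$

**Step 2: the $\mu$-bubbles.** By mollification, choose $h_j\in C^\infty(M_j)$ with $|h_j-h|\le1/j$ and $|\nabla h_j|\le\Lambda+1/j$. Let $E_j\subset M_j$ minimize
$$\mathcal E_j(E)=\operatorname{Per}(E)-\int_Eh_j\,d\mu_j$$
among all sets of finite perimeter. A minimizer exists because $M_j$ is closed. By standard regularity theory, $\partial E_j$ is a smooth embedded two-sided surface, possibly empty, with mean curvature $h_j$.

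For a component $\Xi$ of $\partial E_j$, the second variation with unit normal speed gives
$$\int_\Xi\big(\operatorname{Ric}(n,n)+|A|^2+\partial_nh_j\big)\le0 .$$
By the Gauss equation and Gauss–Bonnet,
$$\int_\Xi\big(\kappa+\tfrac32h_j^2-2|\nabla h_j|\big)\le4\pi\chi(\Xi)\le8\pi, \tag{6.3}$$
where $\chi(\Xi)$ is the Euler characteristic.

Let $\alpha_j$ be the area measure of $\partial E_j$. Comparison with the empty set gives $\alpha_j(Z)\le C$.

These measures are uniformly tight. To see this, let $K\subset Z$ be compact and put $f=d_Z(\cdot,K)$. Comparison with $E_j\cap\{f<t\}$ gives, for almost every $t>0$,
$$\alpha_j(\{f\ge t\})\le\operatorname{Per}(M_j\cap\{f<t\})+C\mu_j(Z\setminus K).$$
Averaging over $0<t<1/l$ and using the coarea formula, we get
$$\alpha_j(\{f\ge1/l\})\le(l+C)\,\mu_j(Z\setminus K).$$
Given $\eta>0$, choose for each integer $l\ge1$ a compact set $K_l$ making the right side at most $2^{-l}\eta$ for all $j$. The set $\bigcap_l\{d_Z(\cdot,K_l)\le1/l\}$ is closed and totally bounded, hence compact. Its complement has $\alpha_j$-measure at most $\eta$.

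**Step 3: the bubbles converge to $\Omega$.** By (F2), after passing to a subsequence, $[\![E_j]\!]$ converges weakly to an integral current $S$. Then $[\![M_j\setminus E_j]\!]\to T-S$, and volume preservation gives
$$\mathbf M(T)\le\mathbf M(S)+\mathbf M(T-S)\le\liminf\mu_j(E_j)+\liminf\mu_j(M_j\setminus E_j)\le\mathbf M(T).$$
So neither sequence loses mass. By (F3), $\mu_j|_{E_j}\to\|S\|$ narrowly and $\|S\|+\|T-S\|=\mu$.

In the smooth ball about $p$, the current $S$ has an integer multiplicity $\theta$ with $|\theta|+|1-\theta|=1$. It is therefore given there by a set of finite perimeter. Since $|Y|\le1$, the divergence theorem gives $\mathbf M(\partial S)\ge\int\operatorname{div}Y\,d\|S\|$. Hence
$$\liminf\mathcal E_j(E_j)\ge\mathbf M(\partial S)-\int h\,d\|S\|\ge\epsilon\int\omega\,d\|S\|\ge\epsilon\int_\Omega\omega\,d\mu. \tag{6.4}$$
The last step uses $0\le\|S\|\le\mu$ and the sign of $\omega$. Equality in that step forces $\|S\|=\mu|_\Omega$.

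For the reverse bound, compare $E_j$ with $M_j\cap\{\rho<t\}$ and average over $r<t<r+\eta$. The coarea formula gives
$$\mathcal E_j(E_j)\le(\eta^{-1}+C)\,\mu_j(\{r\le\rho\le r+\eta\})-\int_{\{\rho<r\}}h_j\,d\mu_j .$$
Let $j\to\infty$ and then $\eta\to0$. Since $\int_\Omega\operatorname{div}Y=|\Sigma|$, we obtain
$$\limsup\mathcal E_j(E_j)\le|\Sigma|-\int_\Omega h\,d\mu=\epsilon\int_\Omega\omega\,d\mu .$$
Thus equality holds throughout (6.4). It follows that $S=[\![\Omega]\!]$ and $\alpha_j(Z)\to|\Sigma|$. By (F3), $\alpha_j\to\mathcal H^2|_\Sigma$ narrowly.

**Step 4: one component carries almost all the area.** Extend oriented normal coordinates on $\overline\Omega$ to a bounded Lipschitz map $y:Z\to\mathbb R^3$. For each component $\Xi$ of $\partial E_j$, with its boundary orientation, put
$$v(\Xi)=\int_\Xi y^1\,dy^2\wedge dy^3 .$$
The Euclidean isoperimetric inequality for the integral cycle $y_\#[\![\Xi]\!]$ gives $|v(\Xi)|\le C|\Xi|^{3/2}$. Therefore
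$$\Big|\sum_\Xi v(\Xi)\Big|\le C\,\alpha_j(Z)\max_\Xi|v(\Xi)|^{1/3}.$$
The left side tends to $4\pi r^3/3$, because $\partial[\![E_j]\!]\to[\![\Sigma]\!]$. So there are components $\Xi_j$ with $|v(\Xi_j)|$ bounded away from zero.

By (F2), a subsequence of $[\![\Xi_j]\!]$ converges to an integral cycle. This cycle is nonzero by the bound on $v$, and it is supported in $\Sigma$ by Step 3. By the constancy theorem it is a nonzero integer multiple of $[\![\Sigma]\!]$. Hence $\liminf|\Xi_j|\ge|\Sigma|$.

The other components thus have total area tending to zero, and the area measure of $\Xi_j$ converges narrowly to $\mathcal H^2|_\Sigma$. Passing to the limit in (6.3) for $\Xi_j$ gives
$$\int_\Sigma\big(\kappa+\tfrac32h^2-2\Lambda\big)\le8\pi .$$
This contradicts (6.2). ∎
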